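\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{dsfont}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Rc}{\mathcal R}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Uniqueness for the vortex-wave system]{Uniqueness for the vortex-wave system with non-constant vorticity, and shrinking inclusions with circulation}
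\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A small inclusion with non-zero circulation in a planar ideal fluid leaves a point vortex when it shrinks. This vortex is pinned if the inclusion is fixed. If it is carried by the flow, one obtains the vortex-wave system of Marchioro and Pulvirenti. For both systems, uniqueness was known when the diffuse vorticity is constant near the point vortices.

We remove this assumption. Weak solutions with bounded vorticity are unique as soon as the initial vorticity has the modulus of continuity $1/|\ln r|$ at each free vortex and is Lipschitz at each pinned vortex. Nothing is required elsewhere. In particular, the vortex-wave system has at most one solution for every H\"older continuous initial vorticity. As a consequence, the Euler flows around finitely many shrinking inclusions with circulation converge without extraction of a subsequence. The proof compares the angular frequencies of the particles which turn around a vortex, and uses a cancellation that occurs each time one particle overtakes another.
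\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lacave and Masmoudi \cite{LM} determined when a planar ideal fluid can cross a region filled with small inclusions. They assume that the circulation around each inclusion is zero, as do the later works on the critical regime \cite{DG,HLW}. They also point out two difficulties. First, an inclusion with non-zero circulation does not disappear when it shrinks: it leaves a point vortex. Second, Yudovich's uniqueness theorem is not available when the limit velocity is singular, so that convergence is then obtained only along subsequences.

These two difficulties meet in the limit problem for inclusions with circulation, whose velocity behaves like $1/|x|$. The same singularity occurs in the vortex-wave system, for which uniqueness has been in question since the work of Marchioro and Pulvirenti \cite{MP1}. We prove uniqueness for both problems for a class of data which contains all smooth initial vorticities.

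\subsection{The perforated domain}

Let $\K$ be the closure of a smooth, bounded, simply connected neighborhood of $0$. Fix distinct points $y_1^0,\dots,y_N^0$ and non-zero numbers $\gamma_1,\dots,\gamma_N$. The fluid occupies
\[
\Omega^\eps:=\R^2\setminus\bigcup_{j=1}^N\big(y_j^0+\eps\K\big).
\]
Given $\omega_0\in L^\infty_c(\R^2)$, let $(u^\eps,\omega^\eps)$ be the global solution of the Euler equations in $\Omega^\eps$ \cite{Kik,Yud} with initial vorticity $\omega_0|_{\Omega^\eps}$. The velocity is tangent to the boundary, vanishes at infinity, and has circulation $\gamma_j$ around the $j$-th inclusion. The circulations and the $L^p$ norms of $\omega^\eps$ are conserved. We extend $u^\eps$ and $\omega^\eps$ by zero.

As in \cite{LM}, the function $\omega_0$ does not depend on $\eps$, and it has no reason to be constant near the inclusions.

\subsection{The limit system and former results}

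Put $K(x)=x^\perp/(2\pi|x|^2)$. We consider $N$ point vortices, each of which is declared \emph{free} or \emph{pinned}, and the system
\begin{gather}
\partial_t\omega+\dv(u\omega)=0,\qquad u=K*\omega+\sum_{j=1}^N\gamma_jK(x-y_j(t)),\label{VW1}\\
\dot y_j=\begin{cases}(K*\omega)(y_j)+\sum_{k\ne j}\gamma_kK(y_j-y_k)&\text{if $j$ is free},\\ 0&\text{if $j$ is pinned},\end{cases}\label{VW2}
\end{gather}
with data $\omega(0)=\omega_0$ and $y_j(0)=y_j^0$. A \emph{weak solution} on $[0,T]$ consists of $\omega\in L^\infty(0,T;L^1\cap L^\infty(\R^2))$ and of Lipschitz curves $y_j$ which do not meet, such that \eqref{VW2} holds almost everywhere and
\[
\int_0^T\!\!\int\omega\,(\partial_t\varphi+u\cdot\nabla\varphi)\,dx\,dt+\int\omega_0\,\varphi(0,\cdot)\,dx=0
\]
for every $\varphi\in C^1_c([0,T)\times\R^2)$ which vanishes near these curves.

The pinned system was studied by Marchioro \cite{Mar}. It was derived from the flow around a shrinking obstacle by Iftimie, Lopes Filho and Nussenzveig Lopes \cite{ILL}, and by Lopes Filho \cite{Lop} in a bounded domain. When all the vortices are free, \eqref{VW1}--\eqref{VW2} is the vortex-wave system. Marchioro and Pulvirenti \cite{MP1} introduced it and proved existence, which is global for a single vortex. Glass, Lacave and Sueur \cite{GLS} derived it from the motion of a small light body.

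Uniqueness was proved by Starovoitov \cite{Sta} for Lipschitz vorticity and by Lacave and Miot \cite{LMi} for bounded vorticity. Both works assume that \emph{$\omega_0$ is constant near the vortices}. This property persists in time, and it makes the singular part of $u$ invisible in the difference of two solutions. To our knowledge, without it uniqueness was unknown even for $\omega_0\in C_c^\infty$. The same assumption underlies the results of \cite{HZ,LZ} in singular domains. For certain corners and rough boundaries it was removed by Agrawal and Nahmod \cite{AN1,AN2}, in situations where the velocity is bounded. On the other side, recent constructions give non-uniqueness for the Euler equations in $\R^2$ with unbounded vorticity which lies in every $L^p$, $p<\infty$ \cite{Choi,Coi}.

\subsection{Main results}

Our assumption bears only on the behavior of $\omega_0$ at the points $y_j^0$.
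\begin{description}
\item[(H)] For each $j$ there are constants $c_j$ and $C$ such that, for almost every $x$ near $y_j^0$,
\[
|\omega_0(x)-c_j|\le\begin{cases}C\,\big|\ln|x-y_j^0|\big|^{-1}&\text{if $j$ is free},\\[1mm] C\,|x-y_j^0|&\text{if $j$ is pinned}.\end{cases}
\]
\end{description}

\begin{theorem}\label{main1}
Let $\omega_0\in L^1\cap L^\infty(\R^2)$ satisfy {\rm(H)}. For every $T>0$, the system \eqref{VW1}--\eqref{VW2} has at most one weak solution on $[0,T]$.
\end{theorem}

There is no condition of sign, smallness or symmetry, and the solutions are only assumed to have bounded vorticity. Together with \cite{MP1}, the theorem shows that the vortex-wave system with one vortex has a unique global solution for every $\omega_0\in C^\alpha_c(\R^2)$, $\alpha>0$, and every position of the vortex. We do not settle the case where $\omega_0$ is merely bounded at a vortex; see Section~\ref{sec:final}.

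\begin{theorem}\label{main2}
Let all the vortices be pinned and let $\omega_0\in L^\infty_c(\R^2)$ satisfy {\rm(H)}. Then \eqref{VW1}--\eqref{VW2} has a unique global weak solution $(u,\omega)$. As $\eps\to0$, without extraction of a subsequence,
\begin{itemize}
\item $\omega^\eps\to\omega$ strongly in $L^2((0,T)\times\R^2)$ for every $T>0$;
\item $u^\eps\to u$ strongly in $L^2_{\loc}\big([0,\infty)\times(\R^2\setminus\{y_1^0,\dots,y_N^0\})\big)$.
\end{itemize}
\end{theorem}

Let us describe the idea for a free vortex. A particle at distance $r$ from the vortex turns with frequency $Y=r^{-2}$. Suppose that the flows of two solutions are at distance $D$, and put $\ell=\ln(1/D)$. Yudovich's estimate gives, for the differences $\delta\theta$ and $\delta Y$ of the angle and of the frequency,
\[
\delta\dot\theta=\delta Y+O(\ell D/r),\qquad \delta\dot Y=O(r^{-2}\,\ell D/r).
\]
These bounds allow a growth rate larger than $1/r$, while uniqueness requires a rate of order $\ell$. We show that the factor $r^{-2}$ disappears after integration over a time of order $1/\ell$.

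The particles whose radius is not close to $r$ have a different frequency, and their effect is absorbed in a corrected action. The other particles are resonant. For them we use the fact that, when one particle overtakes another, the radial velocity which it induces changes sign. This cancellation requires the relative motion to be nearly uniform. The latter fact is the estimate we want to prove, applied to two particles of the same solution, and an induction on the length of the time interval closes the argument.

The corrected action is a first step of classical averaging. It refines the Liapounov function used in \cite{Mar} to keep particles away from a pinned vortex. Integrating a singular interaction along nearly straight paths, with a splitting according to the relative velocity, is an idea of Pfaffelmoser \cite{Pf} and Schaeffer \cite{Sch} for the Vlasov--Poisson system. The differential rotation which we exploit also causes the inviscid damping proved by Ionescu and Jia \cite{IJ}, for small Gevrey perturbations supported away from the vortex.

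In Section~\ref{sec:proof} we state two key propositions and deduce the theorems. Section~\ref{sec:action} proves the first proposition and constructs the action. Section~\ref{sec:res} treats the resonant particles and proves the second one. Section~\ref{sec:final} contains some comments.

\section{Proof of uniqueness and convergence}\label{sec:proof}

\subsection{A priori estimates}

For any weak solution, $K*\omega$ is bounded and log-Lipschitz in $x$. The equation holds for all test functions in $C^1_c([0,T)\times\R^2)$. Indeed, a radial cutoff of size $\rho$ around $y_j(t)$ creates an error $O(\rho)$, because its gradient is orthogonal to $K(x-y_j)$. We may therefore take $\omega$ weakly continuous in time, and then $K*\omega$ is continuous.

When we work near one vortex we drop its index. After rescaling time and vorticity, and reflecting the plane if necessary, we assume that $\gamma=2\pi$. This only affects the constants. We identify $\R^2$ with $\C$ and put
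\[
z=x-y(t)=|z|e^{i\theta},\qquad Y=|z|^{-2},\qquad \kappa=\begin{cases}0&\text{if the vortex is free},\\ 1&\text{if it is pinned}.\end{cases}
\]
Let $\nu$ be the sum of $\omega$ and of the other point vortices, in the variable $z$. The trajectories solve
\begin{equation}\label{ode}
\dot z=iYz+V(t,z),\qquad V=\nabla^\perp\psi,\qquad \psi(t,z)=\frac1{2\pi}\int g(z/z')\,d\nu(t,z'),
\end{equation}
where
\[
g(w)=\ln|1-w|+(1-\kappa)\re w .
\]
We have $\psi(t,0)=0$. We write $\psi_1(t,z)=\nabla\psi(t,0)\cdot z$ for the linear part of $\psi$, which vanishes if $\kappa=0$.

\begin{lemma}\label{lem:flow}
The trajectories of a weak solution do not reach the vortices. They define a measure-preserving flow $X_t$, and $\omega(t)\circ X_t=\omega_0$. Moreover:
\begin{enumerate}
\item[(a)] $|X_t-X_s|\le C|t-s|^{1/2}$;
\item[(b)] if {\rm(H)} holds initially, it holds at $y_j(t)$ for all $t\in[0,T]$, with uniform constants;
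\item[(c)] if $r$ and $\tau|\ln r|$ are small enough and $|z(t)|=r$, then $2r/3\le|z(s)|\le4r/3$ for $|s-t|\le\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a free vortex we have $V(t,0)=0$, so $|\frac d{dt}\ln|z||\le C|\ln|z||$.

Near a pinned vortex we follow \cite{Mar}. We test the equation with $z'\mapsto\ln|z-z'|-\ln|z'|$, after truncating the two logarithms and cutting off at infinity. In the resulting formula for $\partial_t\psi$, the rotation $iz'/|z'|^2$ contributes at most
\[
C\int\frac{|\partial_{\theta'}\ln|z-z'||}{|z'|^2}\,dz'\le C\int\frac{\min(|z|,|z'|)}{|z'|^2|z-z'|}\,dz'\le C .
\]
The field $V$ and the motion of the other vortices also give bounded terms. So $\psi$ is Lipschitz in time near $0$. Since $\ln|z|+\psi$ is a stream function for \eqref{ode}, along a trajectory we get
\[
\Big|\frac d{dt}\big(\ln|z|+\psi\big)\Big|\le C,\qquad |\psi|\le C|z| .
\]

In both cases the vortex is not reached, forward or backward in time, and (c) follows. Away from the vortices $u$ is locally log-Lipschitz and divergence free. Hence the flow is well defined, preserves the measure and transports the bounded solution $\omega$ (see \cite{BC,LMi}). Along a trajectory, $|\ln|z||$ stays comparable to its initial value in the free case, and so does $|z|$ in the pinned case. This gives (b). Finally (a) follows from $|\frac d{dt}|z|^2|\le C$ and $|\dot z|\le C/|z|$.
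\end{proof}

From now on we fix two weak solutions with the same data satisfying (H). By (b), it is enough to prove that they agree for a short time. We choose $r_0\le1/10$ and shorten $T$ so that, for each vortex and in both solutions:
\begin{itemize}
\item the bound in (H) holds initially on $\{|z|<r_0\}$, and the other vortices stay outside $\{|z|\le4r_0\}$;
\item the particles starting in $\{|z|<r_0\}$ stay in $\{|z|<2r_0\}$, and the others stay outside $\{|z|\le r_0/2\}$.
\end{itemize}

A \emph{configuration} is the collection $(X_t,y_1(t),\dots,y_N(t))$ given by one of the two solutions at some time. The distance between two configurations is $\sup|X^1-X^2|+\max_j|y_j^1-y_j^2|$. If it is at most $D$, the classical estimate of the Biot--Savart kernel \cite[Chapter 2]{MP2} gives
\begin{equation}\label{yud}
|(K*\omega^1)(x^1)-(K*\omega^2)(x^2)|\le CD\ln(2+1/D)\qquad\text{when }|x^1-x^2|\le CD .
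\end{equation}
For any quantity $f$ we write $\delta f=f^1-f^2$.

\subsection{Two key propositions}

We define the \emph{frequency} of a particle by
\[
F:=Y\,(1-2\psi_1).
\]
It equals $Y$ for a free vortex. We need to compare two particles of the same solution, as well as the same particle in two solutions. The following definition covers both cases.

\begin{definition}\label{def:pair}
Let $z^1,z^2$ be trajectories, seen from the same vortex, of two solutions chosen among the two fixed ones. The two solutions may be equal. Let $0<r\le10^{-5}r_0$ and $0<D\le100r$, and put
\[
d:=D/r,\qquad\ell:=\ln(1/D).
\]
The pair $(z^1,z^2)$ is \emph{admissible} on an interval $J$, with parameters $(r,D)$, if at every time in $J$ the two configurations are at distance at most $D$ and
\begin{equation}\label{close}
r/2\le|z^1|\le2r,\qquad|\ln z^1-\ln z^2|\le\min(8,d).
\end{equation}
Here $\ln z^1$ and $\ln z^2$ are continuous branches, with imaginary parts $\theta^1$ and $\theta^2$.
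\end{definition}

For such a pair we have $|z^2|\asymp r$, $|z^2|\le r_0/8$, $|\delta z|\le CD$ and $1\le|\ln r|\le C\ell$. We will check in \eqref{basic} that
\begin{equation}\label{FY}
|\delta F-\delta Y|\le C\kappa\,d/r .
\end{equation}

\begin{proposition}[Angle]\label{prop:angle}
For an admissible pair on an interval $J$ of length $\tau$, and for $s,t\in J$,
\[
\Big|\delta\theta(t)-\delta\theta(s)-\int_s^t\delta F\Big|\le C(r+\tau\ell)\,d .
\]
\end{proposition}

\begin{proposition}[Frequency]\label{prop:freq}
There are constants $A$ and $\Lambda$ such that, for every admissible pair on an interval $J$ of length $\tau\le1/(\Lambda\ell)$,
\[
\osc_J\,\delta F\le A\,\ell\,d .
\]
\end{proposition}

They are proved in Sections~\ref{sec:action} and~\ref{sec:res}.

\subsection{Proof of Theorem~\ref{main1}}

Let $D(t)$ be the largest distance between the configurations of the two solutions at a common time in $[0,t]$. It is continuous by Lemma~\ref{lem:flow}(a). Suppose that it is not identically zero. Restarting from the last time at which it vanishes, we may assume that $D(t)>0$ for $t>0$.

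Let $0<\beta\le1/(2\Lambda)$ be a small constant. For large $n$, let $t_n$ be the first time at which $D(t_n)=\beta^n$. We claim that
\begin{equation}\label{osgood}
t_n-t_{n+1}\ge\frac{\beta}{n\ln(1/\beta)}\qquad\text{for all large }n .
\end{equation}
This is absurd, because the series diverges.

Put $D=\beta^n$, $\ell=\ln(1/D)$, $\tau=\beta/\ell$ and $t=t_{n+1}$, so that $D(t)=\beta D$. Suppose that $t_n-t<\tau$. We take $n$ so large that $D\le\beta\sqrt\tau$ and $\sqrt\tau\le\beta$. The constants $C$ below do not depend on $\beta$ or $n$. If $\beta$ is small, Lemma~\ref{lem:flow}(c) applies over times of length $\tau$ at all small distances $r\ge D/100$, since $\tau|\ln r|\le C\beta$.

\medskip
\noindent{\bf Step 1: the vortices and the distant particles.}
By \eqref{yud}, $|\delta y_j|\le\beta D+C\tau\ell D\le C\beta D$ on $[t,t_n]$. Consider a particle which, in the first solution at time $t$, is at distance at least $\sqrt\tau$ from all the vortices. It stays at distance at least $\sqrt\tau/2$, so
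\[
\frac d{ds}|\delta X|\le C\ell D+\frac C\tau\big(|\delta X|+\beta D\big).
\]
Gronwall's lemma gives $|\delta X(t_n)|\le C\beta D$.

\medskip
\noindent{\bf Step 2: the closest particles.}
Suppose that $|z^1(t)|\le D/100$ for some vortex. Then $|z^2(t)|\le D/50$. By Lemma~\ref{lem:flow}(c), neither $|z^1|$ nor $|z^2|$ reaches $D/20$ before $t_n$. Hence $|\delta z(t_n)|\le D/10$.

\medskip
\noindent{\bf Step 3: the rotating particles.}
Suppose that $r:=|z^1(t)|\in[D/100,\sqrt\tau]$. Put $d=D/r$ and $t_-=\max(0,t-\tau)$. On $[t_-,t]$ we have $|\delta z|\le\beta D$, so $|\delta\ln z|\le C\beta d$ for a suitable choice of the branches. Let $t_+\le t_n$ be the largest time such that
\begin{equation}\label{boot}
|\delta\ln z|\le d/100\quad\text{on }J=[t_-,t_+].
\end{equation}
The pair is admissible on $J$ with parameters $(r,D)$, and $|J|\le2\tau\le1/(\Lambda\ell)$.

If $t\ge\tau$, Proposition~\ref{prop:angle} on $[t_-,t]$ shows that the mean of $\delta F$ on this interval is $O(\beta d/\tau)$. If $t<\tau$, we use instead that $\delta F(0)=0$. In both cases Proposition~\ref{prop:freq} gives
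\[
\sup_J|\delta F|\le C\beta d/\tau+A\ell d\le C\beta d/\tau .
\]
By Proposition~\ref{prop:angle} again, $|\delta\theta|\le C\beta d$ on $J$. By \eqref{FY} and $r^2\le\tau$,
\[
\big|\delta\ln|z|\big|\le Cr^2|\delta Y|\le C\beta d+Crd\le C\beta d .
\]
If $\beta$ is small, the inequality in \eqref{boot} is therefore strict, and $t_+=t_n$. It follows that $|\delta z(t_n)|\le D/10$.

\medskip
The three steps give $D=D(t_n)\le D/10+C\beta D$, which is false for small $\beta$. This proves \eqref{osgood} and the theorem.\qed

\subsection{Proof of Theorem~\ref{main2}}

Write $y_j=y_j^0$. Let $\mathcal T$ be the conformal map from $\K^c$ onto the exterior of the unit disk with $\mathcal T(\infty)=\infty$ and $\mathcal T'(\infty)>0$. The field
\[
H_j^\eps=\frac1{2\pi}\nabla^\perp\ln\Big|\mathcal T\Big(\frac{x-y_j}\eps\Big)\Big|
\]
is harmonic, is tangent to the $j$-th inclusion, and has circulation $1$ around it. It converges to $K(\cdot-y_j)$ locally uniformly away from $y_j$. Put $U^\eps=K*\omega^\eps+\sum_j\gamma_jH_j^\eps$.

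We compare $u^\eps$ and $U^\eps$ by the orthogonality argument of \cite[Section 2.2]{LM}. The two fields have the same divergence, curl and circulations. Thus $U^\eps-u^\eps=\nabla q^\eps$, with $q^\eps$ harmonic and $\nabla q^\eps=O(|x|^{-2})$.

Near $y_j$, write $U^\eps-\gamma_jH_j^\eps=\nabla^\perp\phi_j$ with $\phi_j(y_j)=0$. The function $\phi_j$ is Lipschitz, uniformly in $\eps$ and $t$. Take $\chi_0\in C_c^\infty$ equal to $1$ near $\K$, and set
\[
w^\eps=\sum_j\nabla^\perp\Big(\chi_0\Big(\frac{x-y_j}\eps\Big)\phi_j\Big).
\]
Then $\|w^\eps\|_{L^2}\le C\eps$. The field $\nabla q^\eps-w^\eps$ is divergence free and tangent to $\partial\Omega^\eps$, so it is orthogonal to $\nabla q^\eps$. Hence
\begin{equation}\label{ueps}
\|u^\eps-U^\eps\|_{L^2(\Omega^\eps)}\le C\eps\qquad\text{uniformly in time.}
\end{equation}

The vorticities are bounded in $L^1\cap L^\infty$. By \eqref{ueps}, $\partial_t\omega^\eps$ is bounded in $L^\infty(\R^+;H^{-1}_{\loc})$ away from the points $y_j$. Along a subsequence, $\omega^\eps(t)\rightharpoonup\omega(t)$ in $L^2$ for every $t$. Then $K*\omega^\eps\to K*\omega$ pointwise and boundedly, and \eqref{ueps} gives the stated convergence of $u^\eps$. We can pass to the limit for test functions which vanish near the $y_j$, so $\omega$ is a weak solution of the pinned system.

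By Theorem~\ref{main1}, the limit does not depend on the subsequence. Finally, Lemma~\ref{lem:flow} gives $\|\omega(t)\|_{L^2}=\|\omega_0\|_{L^2}=\lim\|\omega^\eps(t)\|_{L^2}$, so the convergence of $\omega^\eps$ is strong.\qed

\section{The angle and the action}\label{sec:action}

\subsection{Estimates at a fixed time}

Let $f$ depend on a configuration and on a point $z$. We write
\[
f=\Oc(r^m\ell^q)\qquad\text{if}\qquad|f^1|+|f^2|\le Cr^m\ell^q\quad\text{and}\quad|\delta f|\le Cr^m\ell^q\,d,
\]
whenever the two configurations are at distance at most $D$ and $z^1,z^2$ satisfy \eqref{close}. These bounds can be multiplied. A smooth function of $z\neq0$ which is homogeneous of degree $m$ is $\Oc(r^m)$. By \eqref{yud} and integration along rays,
\begin{equation}\label{std}
V-V(0)=\Oc(r\ell),\qquad\psi-\psi_1=\Oc(r^2\ell),\qquad z\cdot\nabla\psi-\psi_1=\Oc(r^2\ell).
\end{equation}

We label the particles by their initial position $b$, and $z_b$ denotes their current position seen from the vortex. With $c$ the constant in (H), put
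\[
\omega'(b):=(\omega_0(b)-c)\,\mathds 1_{|b-y^0|<r_0}.
\]
By Lemma~\ref{lem:flow}(b), in every configuration,
\begin{equation}\label{mu}
|\omega'(b)|\le C\mu(|z_b|),\qquad\text{where }\mu(s)=\frac1{|\ln s|}\ \text{ if }\kappa=0,\quad\mu(s)=s\ \text{ if }\kappa=1 .
\end{equation}
In particular $|\omega'(b)|\le C|z_b|^\kappa$.

Let $\nu''$ be what remains of $\nu$ when the vorticity $\omega'$ is removed. It has the constant density $c$ on $\{|z|<r_0/2\}$. Let $\zeta$ be a smooth radial function, equal to $0$ for $|z|\le r_0/4$ and to $1$ for $|z|\ge r_0/2$. For $|z|\le r_0/8$,
\begin{equation}\label{split}
\psi=\psi''+\frac1{2\pi}\int g(z/z_b)\,\omega'(b)\,db,\qquad
\psi''=\frac c4|z|^2+\frac1{2\pi}\int\zeta(z')\,g(z/z')\,d\nu''(z').
\end{equation}

We call \emph{coefficient} a complex number $p$, depending only on the configuration, such that
\[
|p|\le C,\qquad|\delta p|\le CD\ln(2+1/D)
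\]
for any two configurations at distance at most $D$.

Suppose that $\kappa=1$. Since $\int|\omega'||z_b|^{-2}db\le C$, formula \eqref{split} gives $|\delta V(0)|\le CD$. So $V(0)=\Oc(1)$, and $\psi_1=\re(p_0z)$ for a coefficient $p_0$. In both cases we deduce from \eqref{ode} and \eqref{std} that
\begin{equation}\label{basic}
\begin{gathered}
V=\kappa\Oc(1)+\Oc(r\ell),\qquad\psi_1=\kappa\Oc(r),\qquad F-Y=\kappa\Oc(r^{-1}),\\
\frac d{dt}\ln z=iY+\kappa\Oc(r^{-1})+\Oc(\ell).
\end{gathered}
\end{equation}

Next we differentiate $\psi''$ in time:
\[
\partial_t\psi''=\frac1{2\pi}\int\nabla_{z'}\big(\zeta(z')g(z/z')\big)\cdot\dot z'\,d\nu''(z').
\]
On $\{|z'|\ge r_0/4\}$, the velocity $\dot z'$ is singular only at the other vortices. At distance $\rho$ from one of them it is $O(1/\rho)$, and the difference of the velocities of a particle in two configurations is $O(\ell D+D/\rho^2)$ as soon as $\rho\geq 4D$. So the integrals of $|\dot z'|$ and $|\delta\dot z'|$ against $|\nu''|$ on this set are $O(1)$ and $O(\ell D)$. Since $g(w)=-\kappa\re w+O(|w|^2)$ near $0$, we obtain
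\begin{equation}\label{ext}
\partial_t\psi''=\kappa\re(p''z)+\Oc(r^2\ell)
\end{equation}
for a coefficient $p''$.

The integrals over the particles near the vortex are estimated by the next lemma.

\begin{lemma}\label{lem:kernel}
Let $m\in\mathbb Z$ and $n,q\in\{0,1\}$. Let $k(z,z')$ be a kernel such that, with $w=z/z'$ and $\varrho=\min(|z|,|z'|,|z-z'|)$,
\[
|k|+\varrho|\nabla k|\le C|z|^m\frac{|w|^{2+n}}{|1-w|}.
\]
Let $f_b$ vanish for $|b-y^0|\ge r_0$. Assume that $|f_b|\le C|z_b|^n|\ln|z_b||^q$, and that $|\delta f_b|\le CD|z_b|^{n-1}\ell^q$ when $|z^1_b|\ge4D$. Then
\[
\int k(z,z_b)f_b\,db=\Oc(r^{m+2+n}\ell^{q+1}).
\]
\end{lemma}

\begin{proof}
The integrand is at most $Cr^{m+2+n}|\ln|z_b||^q\,|z_b|^{-1}|z-z_b|^{-1}$, and $b\mapsto z_b$ preserves the measure. This gives the bound on the integral. It also gives the bound on the difference unless $d$ is small, which we now assume.

The labels with $\varrho\le CD$ contribute at most $Cr^{m+1+n}D\ell^q$ in each configuration. For the others we use the mean value theorem. Their contribution to the difference is at most
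\[
CDr^{m+2+n}\ell^q\int_{\varrho\ge D}\frac{dz'}{\varrho\,|z'|\,|z-z'|}\le CDr^{m+1+n}\ell^{q+1}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:angle}}

For a pinned vortex, some terms are too large by a factor $1/r$. They average out over a rotation.

\begin{lemma}\label{lem:rot}
Let $\kappa=1$, let $p$ be a coefficient and let $m=\pm2$. For an admissible pair on an interval $J$ of length $\tau$, and for any interval $J'\subset J$,
\[
\Big|\int_{J'}\delta\big(|z|^m\re(pz)\big)\,dt\Big|\le C(r+\tau\ell)\,r^{m+1}D .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:flow}(a), the configurations of one solution at times $s$ and $t$ with $|t-s|\le r^2$ are at distance at most $Cr$. Hence $|p^1(t)-p^1(s)|\le Cr\ell$. Extend $p^1$ by constants outside $J$, and let $\bar p$ be its mollification at the time scale $r^2$. Then
\[
|\bar p|\le C,\qquad|p^1-\bar p|\le Cr\ell,\qquad|\dot{\bar p}|\le C\ell/r .
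\]
Replacing first $p^2$ by $p^1$, and then $p^1$ by $\bar p$, changes the integral by $O(\tau\ell r^{m+1}D)$.

Put $\Phi(t,z)=|z|^{m+2}\im(\bar p(t)z)$. By \eqref{ode}, along both trajectories,
\[
|z|^m\re(\bar pz)=Y\partial_\theta\Phi=\frac d{dt}\Phi-\partial_t\Phi-V\cdot\nabla\Phi .
\]
We have $|\delta\Phi|\le Cr^{m+2}D$ and $|\delta(\partial_t\Phi)|+|\delta(V\cdot\nabla\Phi)|\le C\ell r^{m+1}D$. The lemma follows.
\end{proof}

By \eqref{ode} and \eqref{std},
\[
\dot\theta=Y(1+z\cdot\nabla\psi)=F+3Y\psi_1+\Oc(\ell).
\]
The last term contributes $O(\tau\ell d)$ to the increment of $\delta\theta$. The middle term vanishes if $\kappa=0$. If $\kappa=1$, it contributes $O((r+\tau\ell)d)$ by Lemma~\ref{lem:rot} with $m=-2$. This proves Proposition~\ref{prop:angle}.\qed

\medskip
When $\tau\ell\le1$, the proposition and \eqref{close} give $|\int_J\delta F|\le Cd$. Consequently
\begin{equation}\label{mean}
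|\delta F(s)|\le Cd/\tau\quad\text{for some }s\in J .
\end{equation}

\subsection{The corrected action}

For a particle $z$ and a label $b$, we write
\[
w=z/z_b=e^{\eta+i\xi},\qquad Y_b=|z_b|^{-2}=Ye^{2\eta}.
\]
So $\xi$ is the relative angle. Let $\chi(\eta)$ be smooth, equal to $1$ for $|\eta|\le1$ and to $0$ for $|\eta|\ge2$. We define
\begin{gather*}
G(w)=\frac{1-\chi(\eta)}{1-e^{2\eta}}\,g(w),\qquad\Psi=\psi''+\frac1{2\pi}\int G(z/z_b)\,\omega'(b)\,db,\qquad I=|z|^2e^{2\Psi},\\
\Gamma(\xi,\eta)=\chi(\eta)\,g(e^{\eta+i\xi}),\qquad\Rc=\int\partial_\xi\Gamma(\xi,\eta)\,\omega'(b)\,db .
\end{gather*}
The function $G$ is smooth on $\C\setminus\{0\}$. The term $\Rc$ collects the resonant particles.

\begin{lemma}\label{lem:action}
Assume that $r^2\ell\le1$. Then $I\asymp r^2$, $1/I=F+\Oc(\ell)$ and $\Rc=\Oc(r^2\ell)$. There is a coefficient $p$ such that, along trajectories,
\begin{equation}\label{Idot}
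\dot I=-\frac1\pi\Rc+2\kappa|z|^2\re(pz)+\Oc(r^4\ell^2).
\end{equation}
In particular $|\dot I|\le Cr^2\ell$.
\end{lemma}

\begin{proof}
The function $g-G$ is $O(|w|^{4-\kappa})$ at $0$ and $O(|w|)$ at infinity, and it has a logarithmic singularity at $w=1$. Its derivatives satisfy the corresponding bounds. We apply Lemma~\ref{lem:kernel}, with $f_b=\omega'(b)$ and $n=\kappa$, to the kernels $g-G$, $\nabla_z(g-G)$ and $\partial_\xi\Gamma$. This gives
\begin{equation}\label{three}
\Psi-\psi=\Oc(r^{2+\kappa}\ell),\qquad\nabla(\Psi-\psi)=\Oc(r^{1+\kappa}\ell),\qquad\Rc=\Oc(r^{2+\kappa}\ell).
\end{equation}
So $\Psi=\psi_1+\Oc(r^2\ell)$. As $r^2\ell\le1$, it follows that
\begin{equation}\label{exp}
e^{2\Psi}-1=\kappa\Oc(r)+\Oc(r^2\ell),\qquad e^{-2\Psi}=1-2\psi_1+\Oc(r^2\ell).
\end{equation}
This proves the first three assertions.

Let $H=\ln|z|+\Psi$. Using $z\cdot V=-\partial_\theta\psi$ and $V\cdot\nabla\psi=0$, we find
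\[
\dot H=-Y\partial_\theta(\psi-\Psi)+V\cdot\nabla(\Psi-\psi)+\partial_t\Psi .
\]
Since $z_b$ also solves \eqref{ode},
\[
\partial_t\Psi=\partial_t\psi''+\frac1{2\pi}\int\big(-Y_b\,\partial_\xi G+V(z_b)\cdot\nabla_{z_b}G\big)\,\omega'(b)\,db ,
\]
and the integral converges absolutely. By the choice of $G$,
\[
-Y\partial_\xi(g-G)-Y_b\,\partial_\xi G=-Y\partial_\xi\Gamma .
\]
Therefore
\begin{equation}\label{Hdot}
\dot H=-\frac Y{2\pi}\Rc+V\cdot\nabla(\Psi-\psi)+\partial_t\psi''+\frac1{2\pi}\int V(z_b)\cdot\nabla_{z_b}G\;\omega'(b)\,db .
\end{equation}

The second term is $\Oc(r^2\ell^2)$ by \eqref{basic} and \eqref{three}. The third one is given by \eqref{ext}. In the last one we write $G=(G+\kappa\re w)-\kappa\re w$.

The function $G+\kappa\re w$ is $O(|w|^2)$ at $0$ and $O(|w|)$ at infinity. So Lemma~\ref{lem:kernel} applies to its gradient in $z_b$, with $m=-1$, $n=q=1$ and $f_b=\omega'(b)V(z_b)$. The bounds on $f_b$ follow from \eqref{yud}, together with $V(0)=0$ if $\kappa=0$ and with \eqref{mu} if $\kappa=1$. This part is thus $\Oc(r^2\ell^2)$.

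The remaining part is $\kappa\re(p'z)$, where
\[
p'=\frac1{2\pi}\int\frac{V(z_b)}{z_b^2}\,\omega'(b)\,db .
\]
For $\kappa=1$ this is a coefficient. Indeed $|\omega'(b)|\le C|z_b|$, so the labels with $|z_b|\le4D$ contribute $O(D)$, and the others contribute $O(D\ln(2+1/D))$ to $\delta p'$.

With $p=p'+p''$, we have shown that
\[
\dot H=-\frac Y{2\pi}\Rc+\kappa\re(pz)+\Oc(r^2\ell^2).
\]
We multiply by $2I=2|z|^2e^{2\Psi}$. By \eqref{three}, \eqref{exp} and $\re(pz)=\Oc(r\ell)$, the terms which contain $e^{2\Psi}-1$ are $\Oc(r^4\ell^2)$. This gives \eqref{Idot}.
\end{proof}

\begin{corollary}\label{cor:red}
Consider an admissible pair on an interval $J$ of length $\tau\le1/\ell$.
\begin{enumerate}
\item[(i)] If $r^2\ell\le1$, then
\[
\osc_J\,\delta F\le C\ell d+Cr^{-4}\sup_{J'\subset J}\Big|\int_{J'}\delta\Rc\,dt\Big| ,
\]
where $J'$ ranges over intervals.
\item[(ii)] If $\tau\le r^2$, then $\osc_J\delta F\le C\ell d$.
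\end{enumerate}
\end{corollary}

\begin{proof}
(i) By \eqref{Idot} and Lemma~\ref{lem:rot} with $m=2$,
\[
\osc_J\,\delta I\le C\ell r^4d+\frac1\pi\sup_{J'\subset J}\Big|\int_{J'}\delta\Rc\,dt\Big| .
\]
Take $s$ as in \eqref{mean}. Since $1/I=F+\Oc(\ell)$, we have $|\delta(1/I)(s)|\le Cd/\tau$. For $t\in J$,
\[
\delta(1/I)(t)=\frac{(I^1I^2)(s)}{(I^1I^2)(t)}\,\delta(1/I)(s)-\frac{\delta I(t)-\delta I(s)}{(I^1I^2)(t)} .
\]
The first quotient is $1+O(\tau\ell)$, because $|\dot I|\le Cr^2\ell$. Hence $\osc_J\delta(1/I)\le C\ell d+Cr^{-4}\osc_J\delta I$, and (i) follows.

(ii) If $r^2\ell\le1$, use (i) and $|\delta\Rc|\le Cr^2\ell d$. If $r^2\ell>1$, then $1/r\le\ell$. By \eqref{basic}, we then have $\dot Y=\Oc(r^{-2}\ell)$ and $F-Y=\Oc(\ell)$, which gives the result.
\end{proof}

\section{The resonant particles}\label{sec:res}

In this section we prove Proposition~\ref{prop:freq}. By Corollary~\ref{cor:red}, we have to improve the pointwise bound $|\delta\Rc|\le Cr^2\ell d$ by a factor $r^2/\tau$ after averaging in time.

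\subsection{One passage}

\begin{lemma}\label{lem:pass}
Let $\Theta\in C^2(\R^2)$ be supported in the closed unit disk, with $\|\Theta\|_{C^2}\le1$. Let $W^1,W^2$ be Lipschitz paths in $\R^2$, defined on an interval $J'$. Assume that for some $v\in\R$, $\sigma>0$ and $e\le1$,
\[
|\dot W^1-(v,0)|\le\sigma,\qquad|\delta W|\le e,\qquad|\delta\dot W|\le\sigma e .
\]
Then
\[
\Big|\int_{J'}\big(\partial_1\Theta(W^1)-\partial_1\Theta(W^2)\big)\,dt\Big|\le\frac{Ce}{|v|+\sigma}\,\big(n+\sigma|J'|\big),
\]
where $n$ is the number of endpoints of $J'$ at which $|W^1|<2$. Under the first assumption alone, the integral of $\partial_1\Theta(W^1)$ obeys the same bound with $e=1$.
\end{lemma}

\begin{proof}
If $|v|\le\sigma$, we bound the integrand by $Ce$. Otherwise we use, for both paths, the identity
\[
v\,\partial_1\Theta(W)=\frac d{dt}\Theta(W)-\nabla\Theta(W)\cdot\big(\dot W-(v,0)\big).
\]
The last terms differ by $O(\sigma e)$. The boundary values differ by $O(e)$, and they both vanish at an endpoint where $|W^1|\ge2$. The proof for one path is the same.
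\end{proof}

\subsection{Decomposition of the kernel}

The function $\Gamma$ is defined on the cylinder $(\R/2\pi\mathbb Z)\times\R$ and is supported in $|\eta|\le2$. It is smooth except at the origin. There it differs from $\ln\rho$, $\rho=|(\xi,\eta)|$, by a smooth function.

Let $L$ be smooth on $[0,\infty)$, constant near $0$ and equal to $\ln$ on $[1,\infty)$. For $\lambda=2^{-n}/10$, $n\ge0$, put
\[
\Gamma_\lambda=L(2\rho/\lambda)-L(\rho/\lambda)-\ln2 .
\]
This function is supported in $\rho\le\lambda$, and $\Gamma-\sum_\lambda\Gamma_\lambda$ is smooth. We split this remainder into finitely many pieces supported in disks of radius $1/10$, and we denote these pieces by $\Gamma_\lambda$ too, with $\lambda=1/10$. Altogether
\[
\Gamma=\sum_\lambda\Gamma_\lambda,\qquad|\nabla^j\Gamma_\lambda|\le C\lambda^{-j}\quad(j\le2),
\]
and each $\Gamma_\lambda$ is supported in a disk $B_\lambda$ of radius $\lambda$. On the doubled disk $2B_\lambda$ we have $|(\xi,\eta)|\le\min(8,C\lambda)$, for a suitable determination of $\xi$. We write $\Rc=\sum_\lambda\Rc_\lambda$ accordingly.

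\subsection{Proof of Proposition~\ref{prop:freq}}

We prove by induction on $k\ge0$ the following statement.
\begin{quote}
$(P_k)$\quad Proposition~\ref{prop:freq} holds for all admissible pairs with $\tau\le2^kr^2$.
\end{quote}
\emph{In this proof the constants $C$ and $M$ do not depend on $A$, $\Lambda$ or $k$.} We will choose $A$ large, and then $\Lambda\ge MA$ large. Corollary~\ref{cor:red}(ii) gives $(P_0)$.

Assume $(P_k)$. By cutting an interval into $M$ parts, we obtain the following. For every admissible pair with parameters $(r',D')$, and with $d'=D'/r'$ and $\ell'=\ln(1/D')$,
\begin{equation}\label{IH}
\osc_{J'}\,\delta F\le\Lambda\ell'd'\qquad\text{if}\quad|J'|\le M\min\Big(2^kr'^2,\frac1{\Lambda\ell'}\Big).
\end{equation}
Here $M$ is a fixed integer, large enough to absorb the ratios $r^2/r'^2$ and the ratios of logarithms which occur below.

Consider an admissible pair $(z^1,z^2)$ on $J$, with
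\[
r^2<\tau\le\min\Big(2^{k+1}r^2,\frac1{\Lambda\ell}\Big).
\]
Then $r^2\ell\le1/\Lambda$. For large $\Lambda$, both $r$ and $\tau|\ln r|$ are small. By Lemma~\ref{lem:flow}(c), a particle whose radius is comparable to $r$ at one time of $J$ keeps this radius on $J$, up to a factor $2$. All the particles which enter $\Rc$ are of this kind.

Fix a piece $\Gamma_\lambda$ and put
\[
\ell_\lambda=\ln\frac1{\lambda r}=\ell+\ln\frac d\lambda,\qquad\sigma=\frac1\tau+\Lambda\ell_\lambda+\frac\kappa r .
\]
Since $\Lambda\ell\tau\le1$ and $\ell\ge1$,
\begin{equation}\label{sigma}
1\le\sigma\tau\le2+\ln_+\frac d\lambda+\frac{\kappa\tau}r .
\end{equation}
Let $J''\subset J$ be an interval of length at most $1/\sigma$. For a label $b$ and $i=1,2$, let $W^i$ be the position of $(\xi^i,\eta^i)$ relative to the center of $B_\lambda$, divided by $\lambda$. We call \emph{visit} a connected component of $\{t\in J'':|W^i(t)|<2\}$.

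\medskip
\noindent{\bf Step 1: the relative motion is nearly uniform during a visit.}
During a visit $J'$, the trajectories $z^i$ and $z^i_b$ belong to the same solution. They form an admissible pair, with $r'\asymp r$ and $d'=\min(8,C\lambda)$, so that $\ell'\le C\ell_\lambda$. The length of $J'$ is at most $\min(\tau,1/(\Lambda\ell_\lambda))$. Hence \eqref{IH} applies to this pair, and with \eqref{basic} it gives
\[
\osc_{J'}\,(Y^i-Y^i_b)\le C\Big(\Lambda\ell_\lambda+\frac\kappa r\Big)\lambda\le C\sigma\lambda .
\]
By the last formula in \eqref{basic},
\[
|\dot\xi^i-(Y^i-Y^i_b)|+|\dot\eta^i|\le C\Big(\ell_\lambda+\frac\kappa r\Big)\lambda\le C\sigma\lambda .
\]
Let $v$ be the value of $(Y^i-Y^i_b)/\lambda$ at some time of $J'$. We have obtained, on $J'$,
\begin{equation}\label{straight}
|\dot W^i-(v,0)|\le C\sigma,\qquad|v|+\sigma\asymp\frac{|Y^i-Y^i_b|}\lambda+\sigma .
\end{equation}

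\medskip
\noindent{\bf Step 2: comparison of the two solutions.}
Suppose that $\lambda\ge C_1d$, where $C_1$ is a large fixed constant. Then $d$ is small. Let $b$ be a label which makes a visit in one of the two solutions. Then $|\delta z_b|\le D$ and $|z_b^1|\asymp r$. So $(z_b^1,z_b^2)$ is admissible on $J$, with parameters comparable to $(r,D)$.

We apply \eqref{IH} and \eqref{mean} on $J$, to this pair and to $(z^1,z^2)$. This gives
\[
|\delta F|+|\delta F_b|\le C\Big(\frac1\tau+\Lambda\ell\Big)d\le\frac{Cd}\tau\quad\text{on }J .
\]
Using \eqref{basic} again, we obtain
\begin{equation}\label{compare}
|\delta W|\le e,\qquad|\delta\dot W|\le C\sigma e,\qquad\text{with }e=Cd/\lambda .
\end{equation}
We fix $C_1$ so that $e\le1$. In particular, $\partial_\xi\Gamma_\lambda$ vanishes in both solutions outside the visits of the first one.

\medskip
\noindent{\bf Step 3: integration over the particles.}
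Put
\[
m^i_b(t)=\frac{\mathds 1_{|W^i(t)|<2}}{|Y^i-Y^i_b|/\lambda+\sigma}.
\]
If $\lambda\ge C_1d$, we apply Lemma~\ref{lem:pass} to each visit of the first solution, using \eqref{straight} and \eqref{compare}. If $\lambda<C_1d$, we apply its last assertion to the visits of each solution separately. An endpoint of a visit at which $|W^i|<2$ is an endpoint of $J''$. Summing over the visits, we get in both cases
\begin{equation}\label{onelabel}
\Big|\int_{J''}\delta(\partial_\xi\Gamma_\lambda)\,dt\Big|\le\frac C\lambda\min\Big(1,\frac d\lambda\Big)\sum_{i=1}^2\Big(\sigma\int_{J''}m_b^i\,dt+\sum_{t\in\partial J''}m_b^i(t)\Big).
\end{equation}

At each fixed time, $b\mapsto z^i_b$ preserves the measure, and $dz_b=|z_b|^2d\xi\,d\eta$. On $2B_\lambda$ we have $|Y^i-Y^i_b|\ge r^{-2}|\eta|/C$. Thus, by \eqref{mu} and $\sigma\ge1$,
\begin{equation}\label{logloss}
\int m_b^i(t)\,|\omega'(b)|\,db\le C\mu(r)\,r^2\lambda\int_{|\eta|\le C\lambda}\frac{d\eta}{r^{-2}|\eta|/\lambda+\sigma}\le C\mu(r)\,r^4\lambda^2\,|\ln r| .
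\end{equation}
We multiply \eqref{onelabel} by $|\omega'(b)|$ and integrate in $b$. Since $\sigma|J''|\le1$, this gives
\[
\Big|\int_{J''}\delta\Rc_\lambda\,dt\Big|\le C\min(\lambda,d)\,r^4\mu(r)|\ln r| .
\]

\medskip
\noindent{\bf Step 4: summation.}
Any interval $J'\subset J$ is a union of at most $2\sigma\tau$ intervals such as $J''$. The scales $\lambda$ are dyadic and $d\ge D$, so
\[
\sum_\lambda\min(\lambda,d)\Big(1+\ln_+\frac d\lambda\Big)\le C\ell d .
\]
Together with \eqref{sigma}, this yields
\begin{equation}\label{final}
\Big|\int_{J'}\delta\Rc\,dt\Big|\le C\ell d\,r^4\cdot\mu(r)|\ln r|\Big(1+\frac{\kappa\tau}r\Big).
\end{equation}
The factor after the dot is bounded. It equals $1$ if $\kappa=0$. If $\kappa=1$, it equals $(r+\tau)|\ln r|$, and $\tau|\ln r|\le C\tau\ell\le C$.

Corollary~\ref{cor:red}(i) now gives $\osc_J\delta F\le C\ell d$, with a constant which does not depend on $A$, $\Lambda$ or $k$. We take $A$ larger than this constant and than the one in Corollary~\ref{cor:red}(ii). Then we take $\Lambda\ge MA$ large enough for the smallness conditions above. This proves $(P_{k+1})$, and Proposition~\ref{prop:freq} follows.\qed

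\section{Final remarks and comments}\label{sec:final}

\subsection{Vorticity which is only bounded at a vortex}

For a free vortex, (H) is used only in \eqref{logloss}, to compensate the factor $|\ln r|$. This factor counts the dyadic values of the relative frequency of two resonant particles. Without (H), the right-hand side of \eqref{final} contains the product $\ell|\ln r|$. As $r$ can be a power of $D$, this corresponds to a modulus $D\ln^2(1/D)$, which does not satisfy Osgood's condition. We do not know whether uniqueness holds for every bounded initial vorticity.

\subsection{Free and pinned vortices}

The fluid near a pinned vortex has a non-zero mean velocity with respect to it. The angular velocity of a particle then varies by an amount of order $1/r$ during each turn. We apply Lemma~\ref{lem:pass} only on time intervals of length at most $r$, which explains the factor $\tau/r$ in \eqref{final} and the stronger assumption in (H). We do not know whether this assumption is necessary.

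The two systems coincide for a single vortex at the origin and an even initial vorticity. Indeed, the vortex-wave solution is then even, by Theorem~\ref{main1}, and its vortex does not move. So the logarithmic condition suffices for the pinned system in the class of even solutions.

\subsection{Corners}

Our argument relies on the fact that a particle near a vortex keeps nearly the same radius and the same frequency. It does not apply to the corner singularities of the square and of the segment, which appear in the impermeable regime of \cite{LM}.

\end{document}
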